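\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\e}{\varepsilon}
\newcommand{\dg}{\,d\gamma}
\newcommand{\one}{\mathbf 1}
\newcommand{\rb}{\bar\rho}

\begin{document}

\title[Inelastic Enskog equation]{Haff's law and homogenization for large solutions of the inelastic Enskog equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a freely cooling gas of inelastic hard spheres in a periodic box, described by the Enskog equation with constant contact factor. For weak inelasticity and volume fraction at most $3/10$, we prove that solutions with large, spatially inhomogeneous data obey Haff's law $\theta(t)\sim(\mu t)^{-2}$ and converge in self-similar variables to the homogeneous cooling state, at a rate $t^{-c/(1-\alpha)}$. The data need only a finite entropy and a finite fifth moment, and the admissible restitution coefficients $\alpha$ depend on the data only through the entropy. The proof combines an entropy bound on concentration, a gain of thickness, and hypocoercivity in $L^1$. We also show that inelastic collapse is impossible, at any density and for all such data, when $\alpha$ exceeds a threshold independent of the data.
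\end{abstract}

\tableofcontents

\section{Introduction}

A granular gas consists of macroscopic grains which move freely and lose energy in each collision. Its standard kinetic description is the inelastic Enskog equation, see \cite{BP,Vil}. For spheres of diameter $\sigma$ and restitution coefficient $\alpha\in(0,1)$ in the box $\Omega=(\R/L\mathbb Z)^3$, $L>4\sigma$, it reads
\begin{equation}\label{e:main}
\partial_tf+v\cdot\nabla_xf=Q_\alpha(f,f),\qquad Q_\alpha=Q^+-Q^-,
\end{equation}
\begin{align*}
Q^+(f,g)(x,v)&=\frac{\sigma^2}{\alpha^2}\int_{\R^3\times\Sp}f(x,v^*)\,g(x-\sigma\omega,w^*)\,(u\cdot\omega)_+\,d\omega\,dw,\\
Q^-(f,g)(x,v)&=\sigma^2\int_{\R^3\times\Sp}f(x,v)\,g(x+\sigma\omega,w)\,(u\cdot\omega)_+\,d\omega\,dw .
\end{align*}
Here $u=v-w$, and $(v,w)\mapsto(v^*,w^*)$ is the inverse of the collision map
\[
v'=v-\beta(u\cdot\omega)\omega,\qquad w'=w+\beta(u\cdot\omega)\omega,\qquad \beta=\tfrac{1+\alpha}2 .
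\]
The mass $m=\rb|\Omega|$ and the momentum are conserved, and we work in the frame where the momentum is zero. The temperature $\theta(t)=\frac1{3m}\int|v|^2f\,dx\,dv$ decreases. Haff \cite{Haff} predicted that $\theta(t)\sim t^{-2}$. One expects moreover that the profile
\[
f^\natural(t,x,v)=\theta(t)^{3/2}f\big(t,x,\theta(t)^{1/2}v\big)
\]
forgets the initial datum and becomes independent of $x$. Does this happen when the gas starts far from a homogeneous state?

For spatially homogeneous solutions, Haff's law was proved by Mischler and Mouhot \cite{MM1}, and for variable restitution by Alonso and Lods \cite{AL}. In the weakly inelastic regime, \cite{MM2} shows that $f^\natural$ converges to a unique profile $G_\alpha$. The inhomogeneous results known to us are perturbative and concern the inelastic Boltzmann equation. Tristani \cite{Tri} treats a heated gas that is close to equilibrium or weakly inhomogeneous. Alonso, Lods and Tristani \cite{ALT} obtain Haff's law for small perturbations of the cooling state in Sobolev spaces. For large data, Esteban and Perthame \cite{EP} constructed renormalized solutions of modified inelastic Enskog equations, and the elastic Cauchy problem was studied in \cite{Ark,AC}; these are not results on cooling. For the Boltzmann equation, in which collisions are local in $x$, large-data relaxation is a central open problem even in the elastic case, see \cite{HJKLP}.

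The difficulty is concentration. Inelastic collisions contract phase volume, so there is no H-theorem. The gas may form clusters \cite{GZ}, and the underlying particle system may undergo infinitely many collisions in finite time \cite{MY}.

Our approach comes from the work of Shvydkoy and Teolis \cite{ST} on fluid--particle alignment. Their idea is that, when the interaction is averaged in space, the entropy alone prevents harmful concentration. The density then becomes uniformly thick, and a hypocoercivity argument applies with no smallness of the data. Enskog collisions are also averaged in space, but only over a sphere. Moreover, \eqref{e:main} has no diffusion to spread positivity and no monotone entropy. We implement the idea in the following steps.

\begin{itemize}
\item The number of collisions is controlled by the entropy dissipation, with a constant independent of the datum. This absorbs the inelastic growth of entropy and gives global well-posedness (Theorem \ref{t:global}).
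\item The entropy bound leaves little mass in thin spherical shells. Wherever the dissipation is small, the gas is also thick, and in fact close to a uniform Maxwellian (Proposition \ref{p:rigid}).
\item Thickness generates moments, so no energy can hide at large velocities (Proposition \ref{p:mom}).
\item A hypocoercive estimate in $L^1$, stable as $\alpha\to1$, makes the renormalized dynamics contract towards $G_\alpha$ (Propositions \ref{p:lin} and \ref{p:contr}).
\end{itemize}

The profile $G_\alpha$ and the constant $\mu_\alpha$ in the following statement are recalled in Section \ref{ss:hcs}.

\begin{theorem}[Haff's law and homogenization]\label{t:main}
Suppose that the volume fraction satisfies $\frac\pi6\sigma^3\rb\le\frac3{10}$. There is $c_*=c_*(\sigma,L,\rb)>0$, and for every $H\in\R$ there is $\alpha_*=\alpha_*(\sigma,L,\rb,H)<1$, with the following property. Let $\alpha\in(\alpha_*,1)$, and let $f_0\ge0$ have mean density $\rb$, zero momentum, and
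\[
\int|v|^5f_0\,dx\,dv<\infty,\qquad \int f_0^\natural\log f_0^\natural\,dx\,dv\le H .
\]
Then \eqref{e:main} has a unique global solution, and there is $t_*\in\R$ such that, as $t\to\infty$,
\begin{align*}
\theta(t)^{-1/2}&=\mu_\alpha(t+t_*)+O\big(t^{-c_*/(1-\alpha)}\big),\\
\int\jap v^3\,|f^\natural(t,x,v)-G_\alpha(v)|\,dx\,dv&=O\big(t^{-c_*/(1-\alpha)}\big).
\end{align*}
In particular $t^2\theta(t)\to\mu_\alpha^{-2}$, and the density converges to $\rb$ in $L^1(\Omega)$.
\end{theorem}

Let us comment on the hypotheses. The datum may be unbounded, may contain vacuum, and needs no regularity. The number $m$ of grains and the size of the box are arbitrary. Some restriction on $\alpha$ in terms of the box is expected, because of the shear and clustering instabilities \cite{GZ,BP}. Our $\alpha_*$ is not explicit, and we do not know whether it can be taken independent of $H$. The threshold in the homogeneous theorem of \cite{MM2} also depends on a bound for the datum. The volume fraction enters only through Lemma \ref{l:KM}. Density-dependent contact factors are not treated.

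\subsection{Notation}

Unless stated otherwise, $\alpha\in[\frac12,1]$. Constants depend on $\sigma,L,\rb$ and on the indicated subscripts, but not on $\alpha$. We write
\[
\cT=\partial_t+v\cdot\nabla_x,\qquad \jap v=(1+|v|^2)^{1/2},\qquad \|a\|_k=\int|a|\jap v^k\,dx\,dv,\qquad \|a\|=\|a\|_0,
\]
and $L^1_k$ is the corresponding space. On a time interval $I$ we use the norm
\[
[a]_k=\sup_I\|a\|_k+\int_I\big(\|a\|_{k+1}+\|\cT a\|_k\big)\,dt .
\]
In collision integrals $y=x+\sigma\omega$, $a_*=a(t,y,w)$, $\vartheta$ is the angle between $u$ and $\omega$, and
\[
d\gamma=\sigma^2(u\cdot\omega)_+\,dx\,d\omega\,dv\,dw .
\]
This measure is symmetric under exchange of the two particles. For a density $f$ we put
\[
F=ff_*,\quad F'=f(x,v')f(y,w'),\quad m_k=\|f\|_k,\quad \Gamma_k=\int F\jap v^k\dg,\quad \Lambda_k=\int F\jap v^k\jap w\dg,
\]
\[
\rho=\int f\,dv,\qquad \Phi=\one_{B_\sigma}*\rho\in[0,m].
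\]
The Maxwellian with density $\rb$, zero mean and temperature $1$ is denoted by $M$.

\begin{definition}
A \emph{solution} on a compact interval $I$ is a nonnegative $f\in C(I;L^1_2)\cap L^\infty(I;L^1_5)$ with $\Gamma_4\in L^1(I)$ which satisfies \eqref{e:main} in distributions. A global solution is a solution on every $[0,T]$.
\end{definition}

If $f$ is a solution, so is $\lambda^{-3}f(\lambda t,x,v/\lambda)$ for any $\lambda>0$. We can therefore normalize the temperature to $1$ at any chosen time.

\subsection{A review of the homogeneous cooling state}\label{ss:hcs}

On functions independent of $x$, $Q_\alpha$ is the inelastic Boltzmann operator for hard spheres. We use the following result, rescaled to unit temperature.

\begin{theorem}[\cite{MM1,MM2}]\label{t:MM}
For $\alpha<1$ close to $1$ there are $\mu_\alpha>0$ and a radial function $G_\alpha(v)\ge0$, with density $\rb$, temperature $1$ and all moments finite, such that
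\[
\mu_\alpha\nabla_v\cdot(vG_\alpha)=Q_\alpha(G_\alpha,G_\alpha).
\]
As $\alpha\to1$, $G_\alpha\to M$ in $L^1_k$ for every $k$.
\end{theorem}

The \emph{homogeneous cooling state} is the solution
\begin{equation}\label{e:hcs}
f_\alpha(t,v)=(1+\mu_\alpha t)^3G_\alpha\big((1+\mu_\alpha t)v\big),
\end{equation}
whose temperature is $(1+\mu_\alpha t)^{-2}$. The energy law \eqref{e:energy} below gives
\[
\mu_\alpha=\frac{\pi\sigma^2(1-\alpha^2)}{48\rb}\int G_\alpha(v)G_\alpha(w)|u|^3\,dv\,dw=\big(\tfrac23\sqrt\pi\,\sigma^2\rb+o(1)\big)(1-\alpha^2).
\]
By dominated convergence $Q_\alpha(M,M)\to Q_1(M,M)=0$ in $L^1_3$. Hence also $\|Q_\alpha(G_\alpha,G_\alpha)\|_3\to0$.

\section{Well-posedness}

\subsection{Energy and entropy}

The collision map has Jacobian $\alpha$, and $u'\cdot\omega=-\alpha\,u\cdot\omega$. Thus, for any $\Psi$ and $\psi$,
\begin{equation}\label{e:cv}
\int\Psi(v,w)(u\cdot\omega)_-\,dv\,dw=\alpha^2\int\Psi(v',w')(u\cdot\omega)_+\,dv\,dw,
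\end{equation}
\[
\int Q_\alpha(a,b)\psi\,dx\,dv=\int ab_*\big(\psi(x,v')-\psi(x,v)\big)\dg .
\]
In particular $\|Q^\pm(f,f)\|_k\le C_k\Gamma_k$, mass is conserved locally, and
\begin{equation}\label{e:energy}
\frac d{dt}\int|v|^2f\,dx\,dv=-\frac{1-\alpha^2}4\int F(u\cdot\omega)^2\dg .
\end{equation}

We need a Povzner inequality \cite{Pov}. We have $|v'-w|=s_1|u|$ and $|w'-w|=s_2|u|$, where $s_2=\beta\cos\vartheta$ and $s_1^2+s_2^2\le1$. So $\jap{v'}\le s_1\jap v+3\jap w$ and $\jap{w'}\le s_2\jap v+3\jap w$. For $k>2$,
\[
1-s_1^k-s_2^k\ge s_2^2-s_2^k\ge\kappa_k(\vartheta):=\tfrac12\cos^2\vartheta\,(1-\cos^{k-2}\vartheta).
\]
Therefore
\begin{equation}\label{e:pov}
\jap{v'}^k+\jap{w'}^k\le(1-\kappa_k)\jap v^k+C_k\big(\jap v^{k-1}\jap w+\jap w^k\big).
\end{equation}
Applying this with $v$ the faster of the two velocities, we get
\begin{equation}\label{e:mk}
\frac d{dt}m_k\le-\int\kappa_kF\jap v^k\dg+C_k\Lambda_{k-1}
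\end{equation}
whenever $\Gamma_k$ is integrable in time.

Following \cite{Res,AC}, see also \cite{CCG}, we include the excluded volume in the entropy:
\[
\cH=\int f\log f\,dx\,dv+\frac12\int\rho\Phi\,dx,\qquad D=\frac12\int\big(\sqrt F-\alpha\sqrt{F'}\big)^2\dg .
\]
The continuity equation and the divergence theorem give
\begin{equation}\label{e:TPhi}
\cT\Phi=\sigma^2\int f_*\,(u\cdot\omega)\,d\omega\,dw .
\end{equation}
Together with \eqref{e:cv}, they also give $\frac d{dt}\frac12\int\rho\Phi=\frac12\int(F-\alpha^2F')\dg$.

For use in the approximation scheme, suppose that $F$ is replaced in $Q^\pm$ by $\chi F$, where $0\le\chi\le1$ is symmetric in the two particles. Suppose also that $f$ lies between two Gaussians. Then $\frac d{dt}\int f\log f=\frac12\int\chi F\log(F'/F)\dg$. Apply $p\log(q/p)\le q-p-(\sqrt p-\sqrt q)^2$ with $p=F$ and $q=\alpha^2F'$. This yields
\begin{equation}\label{e:Hchi}
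\frac d{dt}\cH+\frac12\int\chi\big(\sqrt F-\alpha\sqrt{F'}\big)^2\dg\le|\log\alpha|\,\Gamma_0+\frac12\int(1-\chi)F\dg\le2\Gamma_0 .
\end{equation}

The following non-concentration property plays the same role here as in \cite{ST}.

\begin{lemma}\label{l:nc}
On a set of densities with $m_2\le E$ and $\cH\le H$, one has $\cH\ge-C_E$. Uniformly on this set,
\[
\|(f-K)_+\|_1\to0\ \text{ as }K\to\infty,\qquad \int_{U\times\R^3}\jap vf\to0\ \text{ as }|U|\to0 .
\]
\end{lemma}

\begin{proof}
Since $f\log_-f\le|v|^2f+Ce^{-|v|^2/2}$, we have $\cH\ge-C_E$ and $\int f\log_+f\le H+C_E$. Split the integrals according to whether $|v|\le R$ and whether $f\le K$. The part $|v|>R$ contributes at most $E/R$. The part $|v|\le R$, $f>K$ contributes at most $\jap R(H+C_E)/\log K$. The remaining part contributes nothing to the first quantity, and at most $C_RK|U|$ to the second.
\end{proof}

\subsection{A priori estimates}

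We count collisions with an interaction functional of Glimm--Bony type \cite{Bony}. Related functionals were used for the Enskog equation in \cite{Cer,Ha}, and the use of entropy to make an $L^1$ interaction small appears in \cite{Ark}. Our functional is supported on a thin shell.

Let $0<\e\le\sigma$ and $r=y-x$, and consider the pairs which are about to collide:
\[
\mathcal S_\e=\{(x,v,y,w):\ \sigma<|r|<\sigma+\e,\ \ u\cdot r>0,\ \ |r\times u|<\sigma|u|\}.
\]
On $\mathcal S_\e$, define $\vartheta\in[0,\frac\pi2)$ by $\sigma\sin\vartheta=|r\times u|/|u|$. This is the angle of the coming collision. For a measurable $\kappa(\vartheta)\in[0,1]$, put
\[
A_\kappa(a,b)=\int_{\mathcal S_\e}\kappa\Big(1-\frac{|r|-\sigma}\e\Big)a(x,v)b(y,w),\qquad
B_\kappa(a,b)=\frac1\e\int_{\mathcal S_\e}\kappa\,\frac{u\cdot r}{|r|}\,a(x,v)b(y,w).
\]
The largest mass in a shell is denoted by
\[
\eta_\e(a)=\sup_x\int_{\sigma<|y-x|<\sigma+\e}\int a(y,w)\,dw\,dy .
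\]
For $a,b\ge0$ we have
\begin{equation}\label{e:AB}
0\le A_\kappa(a,b)\le\min\{\|a\|\eta_\e(b),\,\eta_\e(a)\|b\|\},\qquad B_\kappa(a,b)\le\e^{-1}\big(\|a\|_1\eta_\e(b)+\|a\|\|b\|_1\big).
\end{equation}

\begin{lemma}\label{l:shell}
If $a,b\ge0$ and $[a]_0,[b]_0<\infty$, then $A_\kappa(a,b)$ is absolutely continuous in time, and
\begin{equation}\label{e:shell}
\int\kappa\,ab_*\dg+\frac d{dt}A_\kappa(a,b)=B_\kappa(a,b)+A_\kappa(\cT a,b)+A_\kappa(a,\cT b).
\end{equation}
Consequently, for functions of any sign,
\begin{equation}\label{e:bil}
\int_I\int|a||b_*|\jap v^j\jap w^l\dg\,dt\le C[a]_j[b]_l,\qquad \int_I\|Q^\pm(a,b)\|_k\,dt\le C_k[a]_k[b]_k .
\end{equation}
\end{lemma}

\begin{proof}
After a change on a null set, $a$ and $b$ are absolutely continuous along every free trajectory. Follow a pair of such trajectories. During a passage through $\mathcal S_\e$ the angle $\vartheta$ is constant. The weight defining $A_\kappa$ starts from $0$, grows at the rate given by the weight of $B_\kappa$, and drops from $\kappa(\vartheta)$ to $0$ when $|r|=\sigma$.

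Apply the product rule along the pair and integrate over all pairs. The pairs which reach $|r|=\sigma$ at $(t,x,\omega,v,w)$ carry the measure $d\gamma\,dt$. This gives \eqref{e:shell}. For \eqref{e:bil}, apply \eqref{e:shell} to $\jap v^j|a|$ and $\jap v^l|b|$ with $\kappa=1$ and $\e=\sigma$.
\end{proof}

\begin{lemma}\label{l:coll}
There is $\eta_0\in(0,1]$ with the following property. Suppose that on $I$ we have $f\ge0$, $[f]_4<\infty$, $\cT f\le Q^+(f,f)$, $m_2\le E$ and $\eta_\e(\jap vf)\le\eta\le\eta_0$. Then
\begin{equation}\label{e:G1}
\int_I\Gamma_1\,dt\le C_E\big(\eta+|I|/\e\big).
\end{equation}
Moreover, for $j=3,4$, the functional $\cG_j=A_1(\jap v^jf,\jap vf)\in[0,m_j]$ satisfies
\begin{equation}\label{e:Gj}
\Lambda_j+2\cG_j'\le C_{E,\e}(1+\Gamma_1)\,m_{j+1}.
\end{equation}
\end{lemma}

\begin{proof}
For $1\le j\le4$, \eqref{e:shell} and \eqref{e:AB} give
\[
\Lambda_j+\cG_j'\le2\e^{-1}m_2m_{j+1}+C_1\eta\,\Gamma_j+C_1\eta_\e(\jap v^jf)\,\Gamma_1 .
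\]
Take $\eta_0\le1/(4C_1)$ and recall that $\Gamma_j\le\Lambda_j$. For $j=1$ both last terms are absorbed, and $\cG_1\le\eta m_1$. This gives \eqref{e:G1}. For $j=3,4$ absorb the first of them, and use $\eta_\e(\jap v^jf)\le m_j$ in the second.
\end{proof}

\subsection{Local well-posedness}

\begin{theorem}\label{t:local}
Let $0\le f_0\in L^1_5$, with $m_2(f_0)\le E$ and $\cH(f_0)\le H$. Then there is a solution on $[0,T_*]$, where $T_*=T_*(E,H)>0$. Solutions are unique, and they satisfy
\begin{equation}\label{e:H}
\cH(t)+\int_0^tD\,ds\le\cH(0)+|\log\alpha|\int_0^t\Gamma_0\,ds .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: stability.} Let $f,\tilde f\ge0$ have finite $[\,\cdot\,]_4$ norms, and let them solve \eqref{e:main} up to error terms whose difference is $R$. Put $h=f-\tilde f$ and $\bar f=\frac12(f+\tilde f)$, so that
\[
\cT h=Q_\alpha(h,\bar f)+Q_\alpha(\bar f,h)+R .
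\]
Let $J=\int|h|\bar f_*\jap w^2\dg$, which is integrable in time by \eqref{e:bil}. Test the equation with $\operatorname{sgn}(h)\jap v^2$ and use $\jap{v'}^2+\jap{w'}^2\le\jap v^2+\jap w^2$. This gives
\[
\frac d{dt}\|h\|_2\le2J+\|R\|_2,\qquad \|\cT h\|\le4J+\|R\| .
\]
Choose $\e$ such that $\eta_\e(\jap v^2\bar f)\le\frac18$ on $I$, and put $\cG=A_1(|h|,\jap v^2\bar f)\in[0,\|h\|]$. By \eqref{e:shell},
\[
J+\cG'\le2\e^{-1}\|\bar f\|_3\|h\|_1+\tfrac18(4J+\|R\|)+\|\cT\bar f\|_2\|h\| .
\]
Hence
\begin{equation}\label{e:stab}
\frac d{dt}\big(\|h\|_2+6\cG\big)+J\le C_\e\big(\|\bar f\|_3+\|\cT\bar f\|_2\big)\|h\|_2+C\|R\|_2 .
\end{equation}
For two solutions such an $\e$ exists, because their orbits are compact in $L^1_2$. Uniqueness follows.

\emph{Step 2: approximation.} In $Q^\pm$, replace $F$ by
\[
\chi F=\min\{F,1/\delta\}\,\one_{|v|^2+|w|^2\le\delta^{-2}},
\]
and take the datum $\min\{f_0,1/\delta\}\one_{|v|\le1/\delta}+\delta e^{-|v|^2}$. This datum converges to $f_0$ in $L^1_5$, and its entropy converges to $\cH(f_0)$.

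The modified operators are bounded, are Lipschitz on bounded sets of $L^\infty$, and vanish for $|v|>1/\delta$. The loss term is at most $C_\delta\|f\|_{L^\infty}f$. So there is a global solution $f^\delta$, which lies between two Gaussians on bounded time intervals. Its energy does not increase, and it satisfies $\cT f^\delta\le Q^+(f^\delta,f^\delta)$ and \eqref{e:Hchi}.

As long as $\cH\le H+2$, Lemma \ref{l:nc} allows us to make $\eta_\e(\jap vf^\delta)$ as small as we wish, with $\e$ depending only on $E$ and $H$. Then \eqref{e:G1} gives $2\int_0^t\Gamma_0\le1$ for $t\le T_*(E,H)$. By \eqref{e:Hchi} and continuity, $\cH\le H+2$ on all of $[0,T_*]$ for small $\delta$.

As in \eqref{e:mk}, we have $m_5'\le C\Lambda_4$. Combined with \eqref{e:Gj}, this gives
\[
\frac d{dt}\big(m_5+2(C+1)\cG_4\big)+\Lambda_4\le C_{E,H}(1+\Gamma_1)m_5 .
\]
Thus $\sup m_5$ and $\int_0^{T_*}\Lambda_4$ are bounded uniformly in $\delta$.

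\emph{Step 3: the error vanishes.} We drop the index $\delta$ and put $K=\delta^{-1/2}$. Then
\[
(1-\chi)F\le F\big(\one_{f>K}+\one_{f_*>K}+\one_{|v|^2+|w|^2>\delta^{-2}}\big).
\]
The last term contributes $O(\delta)$ to $\int_0^{T_*}\!\int(1-\chi)F\dg\,dt$. For the other two, apply \eqref{e:shell} to $a=(f-K/2)_+$ and $b=f$, with an arbitrary width $\e'$. Since $a\ge\frac12f\one_{f>K}$ and $\cT a\le Q^+(f,f)$,
\[
\int_0^{T_*}\!\!\int F\one_{f>K}\dg\,dt\le C\sup_t\eta_{\e'}(f)+C_{\e'}\sup_t\|(f-K/2)_+\|_1 .
\]
Let $\delta\to0$ and then $\e'\to0$, using Lemma \ref{l:nc}. We find that $\int\!\!\int(1-\chi)F\dg\,dt\to0$. By interpolation with the bound on $\int\Gamma_4$, the same holds with the weight $\jap v^2$. Hence $f^\delta$ solves \eqref{e:main} up to an error which tends to $0$ in $L^1(0,T_*;L^1_2)$.

\emph{Step 4: the limit.} By Lemma \ref{l:nc} and the bound on $m_5$, the width $\e$ in Step 1 can be chosen independently of $\delta$. So \eqref{e:stab} shows that $f^\delta$ is Cauchy in $C([0,T_*];L^1_2)$. The bound on $\int J$ shows that $f^\delta f^\delta_*$ is Cauchy in $L^1(d\gamma\,dt)$. The limit solves \eqref{e:main}. Fatou's lemma gives the bounds on $m_5$ and $\Gamma_4$, and turns \eqref{e:Hchi} into \eqref{e:H}. By uniqueness and restarting, \eqref{e:H} extends to any interval on which the solution exists.
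\end{proof}

\subsection{Absence of collapse}

The right side of \eqref{e:H} contains the number of collisions. Our bound \eqref{e:G1} for this number deteriorates as the entropy grows. The next observation breaks the circle.

\begin{lemma}\label{l:free}
For any solution, the function $g=e^\Phi f$ satisfies
\begin{equation}\label{e:free}
e^{-m}\|\cT g\|\le\int|F-\alpha^2F'|\dg\le2D+2\sqrt{2D\Gamma_0}.
\end{equation}
If $\theta\le1$ on $I$, then
\begin{equation}\label{e:GD}
\int_I\Gamma_0\,dt\le C\Big(1+|I|+\int_ID\,dt\Big).
\end{equation}
\end{lemma}

\begin{proof}
Change $\omega$ to $-\omega$ in $Q^+$, and write $F^*=f(x,v^*)f(y,w^*)$. Both $f$ and $\Phi$ are absolutely continuous along almost every free trajectory. By \eqref{e:TPhi},
\[
e^{-\Phi}\cT g=Q_\alpha(f,f)+f\,\cT\Phi=\sigma^2\int(\alpha^{-2}F^*-F)(u\cdot\omega)_-\,d\omega\,dw .
\]
The first inequality in \eqref{e:free} now follows from \eqref{e:cv}. The second follows from $|p^2-q^2|\le(p-q)^2+2p|p-q|$.

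Next apply \eqref{e:shell} to $a=b=g$, with $\e=\sigma$ and $\kappa=1$. Since $F\le gg_*$ and $\|g\|_1\le C$,
\[
\int_I\Gamma_0\le C(1+|I|)+C\int_I\big(D+\sqrt{D\Gamma_0}\big).
\]
The left side is finite, so Young's inequality gives \eqref{e:GD}.
\end{proof}

\begin{theorem}\label{t:global}
For any $\rb>0$ there is $\alpha_0=\alpha_0(\sigma,L,\rb)<1$ such that, for $\alpha\in[\alpha_0,1]$, every $0\le f_0\in L^1_5$ with mean density $\rb$ and finite entropy generates a unique global solution. If $\theta(0)=1$, then
\begin{equation}\label{e:Hglob}
\cH(t)+\frac12\int_0^tD\,ds\le\cH(0)+C(1-\alpha)(1+t).
\end{equation}
\end{theorem}

\begin{proof}
Normalize $\theta(0)=1$. Insert \eqref{e:GD} in \eqref{e:H}, and choose $\alpha_0$ with $C|\log\alpha_0|\le\frac12$. This gives \eqref{e:Hglob} as long as the solution exists. The energy and the entropy are therefore bounded on bounded time intervals. So Theorem \ref{t:local} can be iterated with a step that is bounded below on each such interval.
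\end{proof}

\section{Cooling and homogenization}

From now on $\frac\pi6\sigma^3\rb\le\frac3{10}$, that is, $|B_\sigma|\rb\le2.4$.

\subsection{Functional properties of local equilibria}

Let $U(\xi)=\int_{B_\sigma}e^{-i\xi\cdot x}dx$.

\begin{lemma}\label{l:KM}
We have $1+\rb\,U(\xi)>0$ for all $\xi$. The only density with mean $\rb$ which satisfies $\rho=z\exp(-\one_{B_\sigma}*\rho)$ for some constant $z$ is $\rho=\rb$.
\end{lemma}

\begin{proof}
We have $U(\xi)=3|B_\sigma|(\sin s-s\cos s)/s^3$ with $s=\sigma|\xi|$. The minimum of $3(\sin s-s\cos s)/s^3$ is $-0.0861\ldots$, attained at $s=5.76\ldots$. So $U\ge-|B_\sigma|/11$, and the first claim follows.

Put $Y=|B_\sigma|\rb$. Jensen's inequality gives $\rb\ge ze^{-Y}$, so $\rho\le z\le\rb e^Y$. By concavity of the logarithm and by Plancherel's identity,
\begin{align*}
\frac{|B_\sigma|}{e^Y-1}\int(\rho-\rb)^2&\le\int(\rho-\rb)\log\frac\rho\rb\\
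&=-\int(\rho-\rb)\,\one_{B_\sigma}*(\rho-\rb)\le\frac{|B_\sigma|}{11}\int(\rho-\rb)^2 .
\end{align*}
Since $e^{2.4}-1<11$, we get $\rho=\rb$.
\end{proof}

The next lemma is a form of the Kac--Bernstein theorem.

\begin{lemma}\label{l:Gauss}
Let $p$ be a probability density on $\R^3$ with finite second moment. Suppose that $v\cdot\omega$ and $v-(v\cdot\omega)\omega$ are independent under $p$ for all $\omega$ in a set of positive measure. Then $p$ is a Maxwellian.
\end{lemma}

\begin{proof}
Near the origin, $\ell=\log\hat p$ is $C^2$. Independence means that $\ell$ is the sum of a function of $\xi\cdot\omega$ and a function of the orthogonal component. So each of these $\omega$ is an eigenvector of $\nabla^2\ell(\xi)$. The eigenvectors of a non-scalar matrix meet $\Sp$ in a null set, hence $\nabla^2\ell(\xi)=\lambda(\xi)\mathrm{Id}$.

Then $\partial_i\ell$ depends only on $\xi_i$ for each $i$, so $\lambda$ is constant. Thus $p$ has the same moments as an isotropic Gaussian, and coincides with it.
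\end{proof}

\subsection{Gain of thickness}

\begin{proposition}\label{p:rigid}
Let $\alpha_n\to1$ and $\ell_n\to\infty$. Let $f_n$ be solutions on $[0,\ell_n]$, with mean density $\rb$ and zero momentum, such that
\[
\theta_n\le1,\qquad \cH(f_n)\le H,\qquad \int_0^{\ell_n}D_n\,dt\to0 .
\]
Then a subsequence converges in $C([0,1];L^1)$ to a constant Maxwellian with density $\rb$, zero mean and positive temperature.
\end{proposition}

\begin{proof}
We pass to subsequences without comment.

\emph{Step 1: free transport.} Put $g_n=e^{\Phi_n}f_n$. By Lemma \ref{l:nc}, $g_n(0)\rightharpoonup g_0$ weakly in $L^1$, where $0\le g_0\in L^1_2$ and $\|g_0\|\ge m$. Let $g(t,x,v)=g_0(x-tv,v)$. By Lemma \ref{l:free}, for every $T$,
\begin{equation}\label{e:small}
\int_0^T\!\!\int|F_n-\alpha_n^2F_n'|\dg\,dt\to0,\qquad \sup_{t\le T}\|g_n(t)-g_n(0,x-tv,v)\|\to0 .
\end{equation}

\emph{Step 2: the marginals converge strongly.} For $z\in\omega^\perp$ and $s\in\R$, define
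\[
\mathsf Xp(\omega,z)=\int_\R p(z+s\omega)\,ds,\qquad \mathsf Rp(\omega,s)=\int_{\omega^\perp}p(z+s\omega)\,dz .
\]
For any $\omega'\perp\omega$, the function $\mathsf Rp(\omega,\cdot)$ is a marginal of $\mathsf Xp(\omega',\cdot)$. Hence $\|\mathsf Rp\|_{L^1}\le\|\mathsf Xp\|_{L^1}\le4\pi\|p\|_{L^1}$. We claim that $\mathsf Xg_n\to\mathsf Xg$, and therefore $\mathsf Rg_n\to\mathsf Rg$, strongly in $L^1$ with respect to all variables, for $t\le T$.

By \eqref{e:small} and Lemma \ref{l:nc}, we may replace $g_n$ by the free solution with datum $\min\{g_n(0),K\}\one_{|v|\le K}$, at a cost which vanishes as $K\to\infty$. Subtracting the weak limit, it suffices to treat free solutions $p_n$ which are uniformly bounded, are supported in $|v|\le K$, and tend weakly to $0$. Plancherel's identity in $v$ gives
\[
\|\mathsf Xp_n\|_{L^2}^2=c\int_{\R^3}\frac{d\zeta}{|\zeta|}\int_0^T\!\!\int_\Omega\Big|\int p_n(t,x,v)e^{-i\zeta\cdot v}dv\Big|^2dx\,dt .
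\]
The region $|\zeta|>R$ contributes at most $C/R$. For fixed $\zeta$, the inner integral is uniformly bounded. It tends to $0$ by the averaging lemma \cite{GLPS}: velocity averages of free solutions that are bounded in $L^2$ are locally compact in $L^2_{t,x}$. Dominated convergence proves the claim.

\emph{Step 3: factorization.} Fix $(t,x,\omega)$ outside a null set, and write $v=z+s\omega$, $w=z_*+s_*\omega$. Put
\[
p_n(z,s)=g_n(t,x,z+s\omega),\qquad \pi_n=\mathsf Rg_n(t,x,\omega,\cdot),\qquad q_n=\mathsf Rg_n(t,y,\omega,\cdot).
\]
By Step 2 we may assume that $\pi_n$, $q_n$ and $\mathsf Xg_n(t,x,\omega,\cdot)$ converge in $L^1$. Define
\[
\bar s=s-b(s-s_*),\qquad \bar s_*=s_*+b(s-s_*),
\]
where $b=\beta_n$ if $s>s_*$ and $b=\beta_n/\alpha_n$ if $s<s_*$. This is the collision map on incoming pairs and its inverse on outgoing pairs. Use \eqref{e:small}, together with \eqref{e:cv} on the outgoing pairs, and integrate in $z_*$. We may assume that
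\[
\int\big|p_n(z,s)q_n(s_*)-\alpha_n^{\pm2}p_n(z,\bar s)q_n(\bar s_*)\big|\,|s-s_*|\,dz\,ds\,ds_*\to0,
\]
where $\pm$ is the sign of $s-s_*$.

The weight $|s-s_*|$ can be removed. Indeed, the strip $|s-s_*|<\delta$ contributes at most $C\int_{|s-s_*|<2\delta}\pi_n(s)q_n(s_*)$, which is small uniformly in $n$. The factors $\alpha_n^{\pm2}$ can then be dropped.

Next, $q_n(\bar s_*)$ can be replaced by $q_n(s)$. The error is $\int\pi_n(\bar s)|q_n(\bar s_*)-q_n(s)|\,ds\,ds_*$. The maps $(s,s_*)\mapsto(\bar s,\bar s_*)$ and $(s,s_*)\mapsto(\bar s,s)$ are uniformly bi-Lipschitz, so $\pi_n$ and $q_n$ may be approximated by fixed continuous functions with compact support. For such functions the error tends to $0$, because $\bar s_*-s=(b-1)(s-s_*)$ and $b\to1$.

Finally integrate in $s_*$, noting that $d\bar s=b\,ds_*$. With $\rho_g=\int g\,dv$, we obtain
\begin{equation}\label{e:fact}
g_n(t,x,z+s\omega)\,\rho_g(t,y)\to\mathsf Xg(t,x,\omega,z)\,\mathsf Rg(t,y,\omega,s)\quad\text{in }L^1(\R^3).
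\end{equation}

Let $\mathcal E$ be the set of $(t,x)$ such that $\rho_g(t,x+\sigma\omega)>0$ for a set of $\omega$ of positive measure. For almost every $(t,x)\in\mathcal E$, \eqref{e:fact} shows that $g_n(t,x,\cdot)$ converges in $L^1(\R^3)$. By uniform integrability, $g_n\one_{\mathcal E}\to g\one_{\mathcal E}$ strongly in $L^1$, locally in time. By Lemma \ref{l:Gauss}, $g(t,x,\cdot)$ is a Maxwellian or zero for almost every $(t,x)\in\mathcal E$.

\emph{Step 4: identification.} As $t\to\infty$, the moments $\int g\,(1,v,|v|^2)\,dv$ converge in $L^1(\Omega)$ to their spatial means. For trigonometric polynomials in $x$ this is the Riemann--Lebesgue lemma, and the general case follows by density. In particular the set $\{\rho_g(t)=0\}$, and hence the complement of the time slice of $\mathcal E$, has measure tending to $0$.

Let $M_g$ be the constant Maxwellian with these mean moments. A Maxwellian depends continuously on its moments, and $g(t)$ has the same mass as $M_g$. Therefore $g(t_j)\to M_g$ in $L^1$ along some sequence $t_j\to\infty$. But $\|g(t)-M_g\|$ does not depend on $t$, so $g\equiv M_g$. Thus $\mathcal E$ has full measure. Step 3 and \eqref{e:small} now give $g_n\to M_g$ in $C([0,1];L^1)$.

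Take any $t_n\in[0,1]$. We may assume that $\rho_n(t_n)\rightharpoonup\rho$ in $L^1$, so that $\Phi_n(t_n)\to\one_{B_\sigma}*\rho$ pointwise and boundedly. Then
\[
f_n(t_n)\to M_g\exp(-\one_{B_\sigma}*\rho)\quad\text{in }L^1 .
\]
Lemma \ref{l:KM} gives $\rho=\rb$. So the limit is a constant Maxwellian, which does not depend on the choice of $t_n$. Its mean is zero, by conservation of momentum and the energy bound.
\end{proof}

The convergence just obtained does not yet include the energy. To recover it, we show that in a thick gas every fast particle collides at a rate comparable to its speed.

\begin{proposition}\label{p:mom}
There are $\delta_0,C>0$ such that any solution on $[0,1]$ with $\theta\le1$ and $\sup_{[0,1]}\|\rho-\rb\|_{L^1}\le\delta_0$ satisfies $m_4(1)\le C$.
\end{proposition}

\begin{proof}
We first choose a small $\e\le\sigma/10$, and then $\delta_0\ll\e$. The constants $c_0,C_0$ below do not depend on $\e$. We have $\eta_\e(f)\le C_0\e$, and $\eta_\e(\jap vf)\le C\sqrt\e$ by the Cauchy--Schwarz inequality. So Lemma \ref{l:coll} applies.

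Let $\kappa=\kappa_4$, and put
\[
\cG=A_1(\jap v^4f,f),\qquad \cG^\kappa=A_\kappa(\jap v^4f,f),\qquad \Gamma^\kappa=\int\kappa F\jap v^4\dg .
\]
Both $\cG$ and $\cG^\kappa$ lie in $[0,C_0\e m_4]$. By \eqref{e:shell} and \eqref{e:AB},
\[
\Gamma_4+\cG'\le C_0m_5+C_\e m_4+C\e\Gamma_4+m_4\Gamma_0 .
\]
For small $\e$ this gives
\begin{equation}\label{e:up}
\tfrac12\Gamma_4+\cG'\le C_0m_5+C_\e(1+\Gamma_0)m_4 .
\end{equation}

Next we bound $B_\kappa$ from below. Fix $(x,v)$. Consider the points $y$ of the shell for which the angle between $r$ and $v$ lies in $[35^\circ,40^\circ]$. They form a set of volume at least $c\e$, which carries mass at least $c\rb\e/2$. If $|w|\le|v|/12$, then the angle between $u$ and $v$ is less than $5^\circ$. For such $(y,w)$ the pair lies in $\mathcal S_\e$, and
\[
\tfrac12\le\sin\vartheta\le\tfrac45,\qquad \kappa\ge c,\qquad u\cdot r/|r|\ge|v|/2 .
\]
The velocities $|w|>|v|/12$ carry mass at most $C/|v|^2$. Therefore
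\[
B_\kappa(\jap v^4f,f)\ge c_0m_5-C_\e m_4 .
\]
Since $\cT f\ge-Q^-(f,f)$, the identity \eqref{e:shell} yields
\begin{equation}\label{e:low}
\Gamma^\kappa+(\cG^\kappa)'\ge c_0m_5-C_0\e\Gamma_4-C_\e(1+\Gamma_0)m_4 .
\end{equation}

By \eqref{e:mk}, $m_4'\le-\Gamma^\kappa+C_4\Lambda_3$. Put
\[
Y=m_4-\cG^\kappa+2C_0\e\,\cG+2C_4\cG_3,
\]
which is comparable to $m_4$. Combine \eqref{e:up}, \eqref{e:low} and \eqref{e:Gj} with $j=3$. For small $\e$,
\[
Y'\le-(c_0-2C_0^2\e)m_5+C_\e(1+\Gamma_1)m_4\le-cY^{5/4}+C(1+\Gamma_1)Y .
\]
Thus $Z=Y^{-1/4}$ satisfies $Z'\ge c-C(1+\Gamma_1)Z$. Since $\int_0^1\Gamma_1\le C$ by \eqref{e:G1}, $Z(1)$ is bounded below.
\end{proof}

\begin{proposition}\label{p:enter}
For every $H$ and $\delta>0$ there is $\alpha_1<1$ such that, if $\alpha\in(\alpha_1,1)$ and $f_0$ is as in Theorem \ref{t:main}, then $\|f^\natural(t_0)-M\|_3\le\delta$ for some $t_0\ge0$.
\end{proposition}

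\begin{proof}
Suppose not, and take counterexamples $f_n$ with $\alpha_n\to1$ and $\theta_n(0)=1$. Choose integers $\ell_n\to\infty$ with $\ell_n^2(1-\alpha_n)\to0$. By \eqref{e:Hglob}, $\cH(f_n)$ is bounded on $[0,\ell_n^2]$, and $\int_0^{\ell_n^2}D_n\le C_H$. So some subinterval of length $\ell_n$ carries dissipation at most $C_H/\ell_n$. Translate it to $[0,\ell_n]$.

By Proposition \ref{p:rigid}, a subsequence converges in $C([0,1];L^1)$ to a Maxwellian with density $\rb$. By Proposition \ref{p:mom}, $\|f_n(1)\|_4\le C$ for large $n$. Hence $f_n(1)$ converges in $L^1_3$, and so its temperature converges too. It follows that $f_n^\natural(1)\to M$ in $L^1_3$, a contradiction.
\end{proof}

\subsection{Hypocoercivity}

We linearize at $M$:
\[
L_\alpha h=Q_\alpha(h,M)+Q_\alpha(M,h)=-\nu h+K_\alpha h,\qquad \nu(v)=\pi\sigma^2\int M(w)|u|\,dw\ge\nu_0\jap v .
\]
Here $K_\alpha=K^1+K^2-K^3$, where the operators $K^i$ are positive and are given by
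\begin{equation}\label{e:K}
\int(K^ih)\psi\,dx\,dv=\int h\,M(w)\,\psi_i\dg,\qquad (\psi_1,\psi_2,\psi_3)=\big(\psi(x,v'),\,\psi(y,w'),\,\psi(y,w)\big).
\end{equation}
Write $|K|=K^1+K^2+K^3$. By \eqref{e:pov}, there is $q<1$ such that
\begin{equation}\label{e:Kb}
\big\||K|h\big\|_3\le q\|\nu h\|_3+C\|h\|_2,\qquad \big\||K|h\big\|_2\le\|\nu h\|_2+C\|h\|_2 .
\end{equation}
If $\cT h=L_\alpha h+R$ and $[h]_3<\infty$ on $[0,T]$, it follows that
\begin{equation}\label{e:LY}
\frac d{dt}\|h\|_3\le-c\|h\|_4+C\|h\|_2+\|R\|_3,\qquad [h]_3\le C_T\Big(\|h(0)\|_3+\int_0^T\|R\|_3\,dt\Big).
\end{equation}

Let $S_0(t)$ be free transport damped by $e^{-\nu t}$. Define the Dyson terms $S_j=S_0*(K_\alpha S_0)^{*j}$, with convolution in time. For $\lambda>-\nu_0$, \eqref{e:Kb} gives
\[
\int_0^\infty e^{-\lambda t}\|K_\alpha S_0(t)h\|_3\,dt\le c(\lambda)\|h\|_3,\qquad c(\lambda)=\sup_v\frac{q\nu+C}{\nu+\lambda}.
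\]
Hence, in the operator norm of $L^1_3$,
\begin{equation}\label{e:Dyson}
\|S_j(t)\|\le c(\lambda)^je^{\lambda t}.
\end{equation}
We have $c(\lambda)<1$ for large $\lambda$. By Miyadera's theorem \cite[Section III.3]{EN}, $S^\alpha=\sum_jS_j$ is a strongly continuous semigroup generated by $-v\cdot\nabla_x+L_\alpha$. Its domain is that of $-v\cdot\nabla_x-\nu$, and is contained in $L^1_4$. Its orbits have finite $[\,\cdot\,]_3$ norm. Let
\[
X_0=\Big\{h\in L^1_3:\ \int h\,(1,v,|v|^2)\,dx\,dv=0\Big\}.
\]

The measures that represent $K^2$ for $\alpha=1$ and for $\alpha<1$ are mutually singular. So we cannot perturb the generator in norm. We perturb only the terms with many collisions, in the spirit of \cite{Vid,KL}. The use of polynomial weights follows \cite{GMM}.

\begin{proposition}\label{p:lin}
There are $T\ge1$ and $\alpha_2<1$ such that $\|S^\alpha(T)h\|_3\le\frac18\|h\|_3$ for all $h\in X_0$ and $\alpha\in[\alpha_2,1]$.
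\end{proposition}

\begin{proof}
\emph{Step 1: fast particles and few collisions.} Put
\[
W^\alpha=\sum_{j\ge6}S_j(T)\one_{|v|\le N}.
\]
By \eqref{e:Kb}, the $L^1_2$ norm grows at most exponentially under $S^\alpha$. So \eqref{e:LY} gives $\|S^\alpha(T)\one_{|v|>N}\|\le e^{-cT}+C_T/N$. By \eqref{e:Dyson} with $\lambda=-\nu_0/2$, the terms with $j\le5$ are bounded by $Ce^{-\nu_0T/2}$. Choosing $N=N(T)$ large, we get
\begin{equation}\label{e:SW}
\|S^\alpha(T)-W^\alpha\|\le Ce^{-cT},
\end{equation}
with $c,C$ independent of $T$ and $\alpha$.

\emph{Step 2: $W^1$ is compact, and $W^\alpha\to W^1$ in norm.} By \eqref{e:Dyson} it suffices to treat a single $j\ge6$. By \eqref{e:K}, $S_j(T)$ has a measure-valued kernel $k_\alpha(x_0,v_0)$, which we describe next.

Choose a type in $\{1,2,3\}$ for each of the $j$ collisions. Choose also flight times $\tau_0,\dots,\tau_j>0$ with sum $T$, directions $\omega_i\in\Sp$, and partner velocities $w_i\in\R^3$. According to the type of the $i$-th collision, $v_i$ equals
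\[
v_{i-1}-\beta\big((v_{i-1}-w_i)\cdot\omega_i\big)\omega_i,\qquad w_i+\beta\big((v_{i-1}-w_i)\cdot\omega_i\big)\omega_i,\qquad\text{or}\quad w_i .
\]
The final velocity is $v_j$. The final position is $x_0+\sum\tau_iv_i$, plus a shift $\sigma\omega_i$ for each collision of type 2 or 3. For fixed types, $\tau$ and $\omega$, the final state is an affine function of $\mathbf w=(w_1,\dots,w_j)$. The measure $\jap v^3k_\alpha(x_0,v_0)$ is the sum over types, and the integral over $(\tau,\omega)$, of the images under these affine maps of
\[
\pm\jap{v_j}^3\prod_{i=0}^je^{-\nu(v_i)\tau_i}\prod_{i=1}^j\sigma^2\big((v_{i-1}-w_i)\cdot\omega_i\big)_+M(w_i)\,d\mathbf w .
\]
This density is continuous in $(\alpha,v_0)$. For $|v_0|\le N$ it is dominated by a fixed integrable function of $\mathbf w$.

We claim that, for $\alpha=1$ and almost every $\omega$, the linear part $\mathfrak L:\R^{3j}\to\R^6$ of the affine map is onto. For $\alpha=1$ we have
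\[
v_i=(\mathrm{Id}-\Pi_i)v_{i-1}+\Pi_iw_i,
\]
where $\Pi_i$ is $\omega_i\otimes\omega_i$, or $\mathrm{Id}-\omega_i\otimes\omega_i$, or $\mathrm{Id}$. Since $\det\mathfrak L\mathfrak L^{\mathsf T}$ is analytic on $(\Sp)^j$, it is enough to find one good choice of $\omega$.

Choose the $\omega_i$ among the coordinate vectors, in such a way that the range of $\Pi_i$ contains the coordinate vector with index $i$ modulo $3$. Then the three coordinates decouple, and each is reset at least twice to a free value. The last reset determines that coordinate of $v_j$. The previous one enters the final position with a positive coefficient. So $\mathfrak L$ is onto, which proves the claim.

The image of an $L^1$ density under an affine surjection is an $L^1$ density, and it depends continuously in $L^1$ on both the density and the map. To see this, complete the map to an invertible one, change variables, and integrate out the additional coordinates.

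By dominated convergence in $(\tau,\omega)$, it follows that $k_1(x_0,v_0)\in L^1_3$. It also follows that $k_\alpha(x_0,v_0)$ is continuous, in weighted total variation, at every point $(1,x_0,v_0)$. The set $\Omega\times\{|v_0|\le N\}$ is compact. Hence the kernels $k_1(x_0,v_0)$ form a compact subset of $L^1_3$, and $k_\alpha\to k_1$ uniformly. This proves both assertions.

\emph{Step 3: the elastic generator has no eigenvector in $X_0$ with $\operatorname{Re}\lambda\ge0$.} We work with complex-valued functions. By translation invariance, a nonzero Fourier mode of an eigenvector is again an eigenvector in $X_0$. So we may assume that $h=e^{i\xi\cdot x}\varphi(v)$, with $\varphi\in L^1_4$. Since $\operatorname{Re}\lambda\ge0$, we have $\nu|\varphi|\le|K||\varphi|$.

On functions of $v$ alone, $|K|$ is Grad's operator with all signs positive. It is compact on $L^2(M^{-1})$, and its symmetrized kernel is bounded by $C(|u|+|u|^{-1})e^{-|u|^2/8}$, see \cite[Chapter 7]{CIP}. Hence $|K|\one_{|v|\le R}$ maps $L^1$ into $L^2(M^{-1})$.

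For large $R$, the operator $\nu^{-1}|K|\one_{|v|>R}$ is a strict contraction on $L^2(M^{-1})$, by compactness. It is also a strict contraction on $L^1(\nu\jap v^3)$, by \eqref{e:Kb}. Iterating the inequality for $|\varphi|$, we bound $|\varphi|$ by a Neumann series which converges in $L^2(M^{-1})$. Thus $\varphi$, and then $\nu\varphi$, belongs to $L^2(M^{-1})$.

Put $\psi=h/M$, $\rho_h=\int h\,dv$ and
\[
p=\psi(x,v)+\psi(y,w),\qquad p'=\psi(x,v')+\psi(y,w').
\]
Test the eigenvalue equation with $\bar\psi$. This gives
\begin{align*}
\operatorname{Re}\lambda\int\frac{|h|^2}M&=\frac12\operatorname{Re}\int MM_*\,p\,(\bar p'-\bar p)\dg\\
&=-\frac14\int MM_*|p'-p|^2\dg+\frac14\int MM_*\big(|p'|^2-|p|^2\big)\dg .
\end{align*}
By \eqref{e:cv} and $\int\omega\,d\omega=0$, the last term equals $-\frac{\sigma^2}2\operatorname{Re}\int h\bar h_*\,(u\cdot\omega)$. By \eqref{e:TPhi} and the continuity equation, both applied to $e^{\lambda t}h$, this is $-\operatorname{Re}\lambda\;U(\xi)\int|\rho_h|^2$. Therefore
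\[
\operatorname{Re}\lambda\,\Big(\int\frac{|h|^2}M+U(\xi)\int|\rho_h|^2\Big)=-\frac14\int MM_*|p'-p|^2\dg .
\]
We have $\int|h|^2/M\ge\int|\rho_h|^2/\rb$, so the bracket is nonnegative by Lemma \ref{l:KM}. Hence $p'=p$.

If $\xi=0$, then $\psi$ is a collision invariant, and $h\in X_0$ forces $h=0$. If $\xi\ne0$, then $p'=p$ gives $L_1h=-\sigma^2M\int h_*\,(u\cdot\omega)\,d\omega\,dw$. By \eqref{e:TPhi}, the eigenvalue equation becomes
\[
(\lambda+i\xi\cdot v)\big(h+U(\xi)\rho_hM\big)=0 .
\]
So $h=-U(\xi)\rho_hM$. Integrating in $v$ gives $(1+\rb\,U(\xi))\rho_h=0$, and thus $h=0$.

\emph{Step 4: conclusion.} By Steps 1 and 2, $S^1(T)$ is at distance less than $1$ from a compact operator when $T$ is large. In other words, $S^1$ is quasi-compact. By \cite[Theorem V.3.7]{EN}, the spectrum of its generator in $\operatorname{Re}\lambda\ge0$ consists of finitely many poles of finite algebraic multiplicity. Moreover, $S^1$ decays exponentially on the kernel of the associated spectral projection.

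This projection preserves $X_0$, because mass, momentum and energy are conserved for $\alpha=1$. By Step 3 it vanishes on $X_0$. So $\|S^1(T)h\|_3\le Ce^{-cT}\|h\|_3$ on $X_0$. Using \eqref{e:SW} twice, we get
\[
\|S^\alpha(T)h\|_3\le\big(Ce^{-cT}+\|W^\alpha-W^1\|\big)\|h\|_3,\qquad h\in X_0 .
\]
Choose first $T$, and then $\alpha_2$.
\end{proof}

We now compare a solution with the cooling state \eqref{e:hcs}. Dilations are not Lipschitz in $L^1$, so we match the temperatures by a shift in time.

\begin{proposition}\label{p:contr}
Let $T$ be as in Proposition \ref{p:lin}. There are $\delta_1>0$ and $\alpha_3<1$ with the following property. Let $\alpha\in(\alpha_3,1)$, and let $f$ be a solution with mean density $\rb$, zero momentum, $\theta(0)=1$, and $d:=\|f(0)-G_\alpha\|_3\le\delta_1$. Define $t'\ge0$ by $\theta(t)^{-1/2}=1+\mu_\alpha t'$. Then, for $0\le t\le T$,
\[
|t'-t|\le Cd\le T/2,\qquad \|f^\natural(t)-G_\alpha\|_3\le Cd,\qquad \|f^\natural(T)-G_\alpha\|_3\le d/2 .
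\]
\end{proposition}

\begin{proof}
Below, $o(1)$ denotes quantities that vanish as $\delta_1\to0$ and $\alpha\to1$. The function $z=f-M$ solves
\[
\cT z=L_\alpha z+Q_\alpha(M,M)+Q_\alpha(z,z).
\]
By \eqref{e:LY} and \eqref{e:bil}, $[z]_3\le o(1)+C[z]_3^2$ on every interval $[0,t]\subset[0,T]$. The left side is continuous in $t$, and it is $o(1)$ at $t=0$. So $[f-M]_3=o(1)$ on $[0,T]$. For the same reason $[f_\alpha-M]_3=o(1)$.

The difference $h=f-f_\alpha$ has $h(0)\in X_0$. With $\bar z=\frac12(f+f_\alpha)-M$, it solves
\[
\cT h=L_\alpha h+R,\qquad R=Q_\alpha(h,\bar z)+Q_\alpha(\bar z,h).
\]
By \eqref{e:bil}, $\int_0^T\|R\|_3\le o(1)[h]_3$. So \eqref{e:LY} gives $[h]_3\le Cd$. Now apply \eqref{e:LY} to $h-S^\alpha(t)h(0)$, and use Proposition \ref{p:lin}. This gives
\[
\|h(T)\|_3\le\big(\tfrac18+o(1)\big)d .
\]

By \eqref{e:energy} and \eqref{e:bil},
\[
|\theta(t)-(1+\mu_\alpha t)^{-2}|\le C(1-\alpha)[h]_3\le C(1-\alpha)d .
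\]
Since $\mu_\alpha$ is comparable to $1-\alpha$, this means that $|t'-t|\le Cd$. Also $\|\partial_tf_\alpha\|_3\le\|Q_\alpha(G_\alpha,G_\alpha)\|_3=o(1)$. Hence
\[
\|f(t)-f_\alpha(t')\|_3\le\|h(t)\|_3+o(1)d .
\]
The functions $f(t)$ and $f_\alpha(t')$ have the same temperature. So one and the same dilation maps them to $f^\natural(t)$ and $G_\alpha$. Its norm on $L^1_3$ is at most $(1+\mu_\alpha t')^3=1+o(1)$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Global existence and uniqueness follow from Theorem \ref{t:global}. By Proposition \ref{p:enter} and Theorem \ref{t:MM}, for $\alpha$ close to $1$ there is $t_0$ with $\|f^\natural(t_0)-G_\alpha\|_3\le\delta_1$. We also require $2\mu_\alpha T\le\frac13$.

Put $\lambda(t)=\theta(t)^{-1/2}$, and define inductively
\[
\lambda_n=\lambda(t_n),\qquad t_{n+1}=t_n+T\lambda_n .
\]
Apply Proposition \ref{p:contr} to the solution rescaled to unit temperature at time $t_n$. By induction, for $t\in[t_n,t_{n+1}]$,
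\begin{equation}\label{e:iter}
\|f^\natural(t)-G_\alpha\|_3\le C2^{-n},\qquad |\lambda(t)-\lambda_n-\mu_\alpha(t-t_n)|\le C\mu_\alpha\lambda_n2^{-n}.
\end{equation}
In addition,
\[
\tfrac12\mu_\alpha(t_{n+1}-t_n)\le\lambda_{n+1}-\lambda_n\le2\mu_\alpha T\lambda_n .
\]

The upper bound gives $\lambda_n\le\lambda_0(4/3)^n$. So both errors in \eqref{e:iter} are $O((2/3)^n)$. Summing them, we see that $\lambda(t)-\mu_\alpha t$ converges to a limit $\mu_\alpha t_*$, with an error $O((2/3)^n)$.

The two bounds also give $t_{n+1}=O(\lambda_n)=O(e^{2\mu_\alpha Tn})$. Hence, on $[t_n,t_{n+1}]$,
\[
(2/3)^n=O\big(t^{-\log(3/2)/(2\mu_\alpha T)}\big).
\]
Finally, $\mu_\alpha\le C(1-\alpha)$, and $T$ depends only on $\sigma,L,\rb$. This gives the stated rate.
\end{proof}

\end{document}
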